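\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prb}[thm]{Problem}

\numberwithin{equation}{section}

\def\R{\mathscr{R}}
\def\CC{\mathcal{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\gen#1{\langle{#1}\rangle}
\def\ncl#1{\langle\!\langle{#1}\rangle\!\rangle}
\def\pre#1#2{\langle{#1}\,|\,{#2}\rangle}

\DeclareMathOperator\Mon{Mon}
\DeclareMathOperator\Inv{Inv}
\DeclareMathOperator\Gp{Gp}
\DeclareMathOperator\rk{rk}

\begin{document}

\title{On groups of units of one-relator inverse monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which groups arise as the group of units of a one-relator inverse
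monoid $\Inv\pre{A}{w=1}$. They are exactly the quotients of a finitely
generated subgroup $H$ of a free group $F$ by a set of relators that are all
conjugate in $F$. In particular, every such group of units is finitely
presented, and even coherent. In the second part of the paper we prove that this
class is strictly larger than the class of finitely generated subgroups of
one-relator groups: there is a one-relator inverse monoid whose group of units
is hyperbolic and embeds in no one-relator group. These results answer questions
of Gray and Ru\v{s}kuc and of Gray and Kambites. The main tool for the second
part is a theorem which lifts embeddings into one-relator groups with large
torsion to embeddings of free groups, with bounds that do not depend on the
one-relator group.
\end{abstract}

\maketitle


\section{Introduction}\label{sec:intro}

Adjan \cite{Adj} solved the word problem for the monoids $\Mon\pre{A}{w=1}$ by
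reducing it to the word problem for the group of units, and by proving that the
latter is a one-relator group. Makanin \cite{Mak} extended this to several
relations: the group of units of a monoid defined by $k$ relations of the form
$w=1$ has a presentation with $k$ relators. Interest in the corresponding
\emph{inverse} monoids $\Inv\pre{A}{w=1}$ comes largely from the work of Ivanov,
Margolis and Meakin \cite{IMM}, who reduced the word problem for arbitrary
one-relation monoids to the word problem for inverse monoids of this kind. It is
therefore natural to ask how much of Adjan's theorem survives for them.

The group of units of $\Inv\pre{A}{w=1}$ is always finitely generated
\cite{IMM}. However, Gray and Ru\v{s}kuc \cite{GR} showed that it need not be a
one-relator group, and they proposed two weaker forms of Adjan's theorem. Is the
group of units always finitely presented \cite[Question~8.1]{GR}? Does it always
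embed in some one-relator group \cite[Question~8.3]{GR}? When any finite number
of relators is allowed, Gray and Kambites \cite{GK} proved that the groups of
units are precisely the finitely generated recursively presented groups. For a
single relator they showed that every finitely generated subgroup of a
one-relator group occurs as a maximal subgroup, and they recorded the
description of the groups of units as an open problem.

One case is well understood. If $\Inv\pre{A}{w=1}$ is $E$-unitary, as it is when
$w$ is cyclically reduced \cite{IMM}, then its group of units embeds in
$\Gp\pre{A}{w=1}$. It is then finitely presented, because one-relator groups are
coherent by the theorem of Jaikin-Zapirain and Linton \cite{JZL}. In general the
natural map from the group of units to $\Gp\pre{A}{w=1}$ is not injective, and
this argument is not available.

In the first part of the paper we describe the groups of units for an arbitrary
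relator. They turn out to be the finitely generated members of a class that we
call \emph{partial one-relator groups}. Informally, these are obtained from the
Reidemeister--Schreier presentation of a subgroup of a one-relator group by
omitting some of the relators. In Section~\ref{sec:fp} we prove that partial
one-relator groups are coherent, by combining the homological method of
\cite{JZL} with the Cohen--Lyndon theorem. In Section~\ref{sec:units} we match
them with groups of units. This gives a positive answer to the first question.

In the second part we show that the answer to the second question is negative.
The difficulty is that \emph{all} one-relator groups have to be excluded as
targets, and their subgroups have not been classified. In
Section~\ref{sec:lift} we consider quotients of a free group by large powers of
elements lying in no proper free factor. We prove that every embedding of such a
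quotient in a one-relator group comes from an embedding of free groups which
sends all these elements to conjugates of powers of a single element. In
Section~\ref{sec:example} we choose the elements so that any such embedding of
free groups forces one more relation.


\section{Basic notions and summary of results}\label{sec:summary}

\subsection{Inverse monoids}

We refer to \cite{Law} for inverse monoids and to \cite{Stephen} for their
presentations. All alphabets are finite, words over $A$ may involve inverse
letters, and $FG(A)$ is the free group on $A$. By a \emph{one-relator inverse
monoid} we mean one of the form $\Inv\pre{A}{w=1}$. An element $x$ is a
\emph{right unit} if $xx^{-1}=1$, and a \emph{unit} if also $x^{-1}x=1$. We
write $U(M)$ for the group of units of $M$. A \emph{subgroup} of $M$ is a
subsemigroup that is a group. It is contained in the maximal subgroup $G_e$ at
some idempotent $e$.

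A graph with edges labelled by $A$ is \emph{folded} if no two edges with the
same label have the same initial vertex or the same terminal vertex. We use the
following facts about $M=\Inv\pre{A}{w=1}$.
\begin{itemize}
\item[(I1)] A word representing a right unit is equal in $M$ to its free
reduction \cite[Corollary~3.2]{Gr-Inv}.
\item[(I2)] The group $U(M)$ is generated by the units that are represented by
prefixes of $w$; see \cite[Proposition~4.2]{IMM} and \cite[Theorem~1.3]{GR}.
\item[(I3)] If $w$ labels a closed path at every vertex of a folded graph, then
reading words along paths defines an action of $M$ on the vertices by partial
bijections. This is immediate from the presentation.
\end{itemize}

Let $e$ be an idempotent of any inverse monoid generated by $A$. Its
\emph{Sch\"utzenberger graph} $S\Gamma(e)$ has as vertices the elements of the
$\R$-class of $e$, with an edge labelled by $a\in A$ from $x$ to $xa$ whenever
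both are vertices. This graph is connected and folded. A word $y$ labels a path
from $x$ if and only if $xy\,\R\,x$, and the path then ends at $xy$. The group
$G_e$ acts on $S\Gamma(e)$ by left multiplication, preserving labels.

\subsection{Free groups and one-relator groups}

We use the language of graphs and foldings from \cite{Sta}. The \emph{rank} of a
connected graph is the rank of its fundamental group. A \emph{core graph} is a
finite connected graph in which all vertices have degree at least two.

An element of a free group of rank at least two is \emph{simple} if it lies in a
proper free factor. Free factors are closed under taking roots, so $u$ is simple
if and only if $u^d$ is, for any $d\neq0$. When a free group acts freely on a
tree, we write $\|g\|$ for the translation length of $g$. We record two standard
facts.
\begin{itemize}
\item[(F1)] In a finite connected graph of rank at least two, let $f$ be an edge
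lying on some cyclically reduced closed path. Then every closed path that
crosses $f$ at most once represents a simple element. Indeed, it either
represents a member of a basis or lies in a connected subgraph of smaller rank.
\item[(F2)] If the axes of $g$ and $h$ share a segment of length $\|g\|+\|h\|$,
then $g$ and $h$ commute. Indeed, after replacing $h$ by $h^{-1}$ if necessary,
their commutator fixes a vertex.
\end{itemize}

In the next three theorems $F$ is a free group of finite rank.

\begin{thm}[Cohen and Lyndon \cite{CL}]\label{thm:CL}
Let $1\neq r\in F$, and let $N=\ncl{r}$ be its normal closure. Then $N$ has a
basis consisting of conjugates of $r$, such that every conjugate of $r$ in $F$
is conjugate in $N$ to a member of this basis.
\end{thm}

\begin{thm}[Helfer and Wise \cite{HW}, Louder and Wilton \cite{LW}]\label{thm:cycles}
Let $1\neq\rho\in F$ not be a proper power, and let $H\leq F$ have finite rank
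$k$. Let $\gen{u_1},\dots,\gen{u_l}$ be maximal cyclic subgroups of $H$,
pairwise non-conjugate in $H$, such that $u_i$ is conjugate in $F$ to
$\rho^{d_i}$, where $d_i\neq0$. Then:
\begin{enumerate}
\item $l\leq k$;
\item if $k\geq2$ and some $u_i$ is not simple in $H$, then
$|d_1|+\dots+|d_l|\leq k-1$.
\end{enumerate}
\end{thm}

Part (2) is the main theorem of \cite{LW}. There the inequality is proved unless
some edge of the core graph of $H$ is crossed at most once by the closed lifts
of powers of $\rho$, and (F1) excludes this alternative.

\begin{thm}\label{thm:classical}
Let $\rho\in F$ be a non-empty cyclically reduced word of length $\ell$ that is
not a proper power, and let $G=F/\ncl{\rho^m}$, where $m\geq1$.
\begin{enumerate}
\item The order of every torsion element of $G$ divides $m$
\cite[Section~IV.5]{LSch}, and $G$ has a torsion-free subgroup of finite index
\cite{FKS}.
\item If $m=1$ then $G$ is locally indicable, that is, each of its non-trivial
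finitely generated subgroups maps onto $\Z$ \cite{Bro,How}.
\item If $m\geq2$ then every non-empty reduced word that is trivial in $G$ has a
subword of length $(m-1)\ell$ which is also a subword of a power of $\rho$ or of
$\rho^{-1}$ \cite{New}.
\end{enumerate}
\end{thm}

\subsection{Summary of results}

\begin{defn}
Let $F$ be a free group of finite rank and let $1\neq r\in F$. An
\emph{$r$-pair} $(H,\CC)$ consists of a subgroup $H\leq F$ and a set
$\CC\subseteq H$ of $F$-conjugates of $r$ that is closed under conjugation by
$H$. The subgroup $\gen{\CC}$ is then normal in $H$. A group isomorphic to
$H/\gen{\CC}$, for some $F$, $r$ and $(H,\CC)$, is a \emph{partial one-relator
group}.
\end{defn}

Taking $\CC$ to be the set of all conjugates of $r$ gives the subgroups of
$F/\ncl{r}$. A subgroup of $H/\gen{\CC}$ is again a partial one-relator group,
as one sees by replacing $H$ with the preimage of that subgroup.

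\begin{thm}\label{thm:A}
The following are equivalent for a group $U$:
\begin{enumerate}
\item $U$ is isomorphic to the group of units of a one-relator inverse monoid;
\item $U$ is isomorphic to a finitely generated subgroup of an inverse monoid
of the form $\Inv\pre{A}{u=v}$;
\item $U$ is a finitely generated partial one-relator group;
\item $U\cong H/\gen{\CC}$ for some $r$-pair $(H,\CC)$ with $H$ finitely
generated.
\end{enumerate}
Every such group is finitely presented, and so are all of its finitely generated
subgroups.
\end{thm}

In particular, these groups include the finitely generated subgroups of
one-relator groups (compare \cite[Question~8.5]{GR}). Our second main result
says that there are others.

\begin{thm}\label{thm:B}
There is a one-relator inverse monoid whose group of units is a hyperbolic group
that does not embed in any one-relator group.
\end{thm}


\section{Finite presentability of partial one-relator groups}\label{sec:fp}

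The aim of this section is to prove the following result.

\begin{thm}\label{thm:fp}
Let $(H,\CC)$ be an $r$-pair such that $U=H/\gen{\CC}$ is finitely generated.
Then there is a finitely generated subgroup $H'\leq H$ such that the natural map
$H'/\gen{\CC\cap H'}\to U$ is an isomorphism. Moreover, $U$ is finitely
presented.
\end{thm}

Throughout the section we write $r=\rho^m$, where $m\geq1$ and $\rho$ is not a
proper power, and we put $G=F/\ncl{r}$. We may assume that $\rho$ is cyclically
reduced.

\begin{lem}\label{lem:count}
If $(H,\CC)$ is an $r$-pair and $H$ is finitely generated, then $\CC$ consists
of at most $\rk H$ conjugacy classes of $H$. In particular, $H/\gen{\CC}$ is
finitely presented.
\end{lem}

\begin{proof}
Conjugate elements of a free group that commute are equal. So a maximal cyclic
subgroup of $H$ contains at most one element of $\CC$, and distinct conjugacy
classes in $\CC$ give non-conjugate maximal cyclic subgroups of $H$. Now apply
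Theorem~\ref{thm:cycles}(1).
\end{proof}

\begin{lem}\label{lem:free}
For every $r$-pair $(H,\CC)$, the natural map $H/\gen{\CC}\to G$ has free
kernel. Furthermore, $H/\gen{\CC}$ has a locally indicable subgroup of finite
index.
\end{lem}

\begin{proof}
Let $N=\ncl{r}$, so that the kernel is $(H\cap N)/\gen{\CC}$. By
Theorem~\ref{thm:CL}, $N$ is a free product of infinite cyclic groups, and the
$N$-conjugates of the factors are exactly the $F$-conjugates of $\gen{r}$. By
the Kurosh Subgroup Theorem, $H\cap N$ is the free product of a free group and
of infinite cyclic groups $Z_i$, where the $Z_i$ represent the
$(H\cap N)$-conjugacy classes of non-trivial intersections of $H$ with
conjugates of $\gen{r}$. Each element of $\CC$ generates such an intersection.
Hence $\gen{\CC}$ is the normal closure in $H\cap N$ of some of the factors
$Z_i$, and the quotient is free.

By Theorem~\ref{thm:CL} applied to $\rho$, the kernel of $G\to F/\ncl{\rho}$ is
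a free product of cyclic groups of order $m$. A torsion-free subgroup $G_0$ of
finite index in $G$ meets this kernel in a free group. Local indicability passes
to subgroups and extensions. So, by Theorem~\ref{thm:classical}(2), $G_0$ is
locally indicable, and hence so is its preimage in $H/\gen{\CC}$.
\end{proof}

Now suppose that $U=H/\gen{\CC}$ is finitely generated. Choose a finitely
generated subgroup $H_1\leq H$ that maps onto $U$. Since $H=H_1\gen{\CC}$ and
$\CC$ is countable, we can write $H$ as the union of a chain
$H_1\leq H_2\leq\cdots$, in which each $H_j$ is generated by $H_1$ and finitely
many elements of $\CC$. Put
\[
\CC_j=\CC\cap H_j,\qquad U_j=H_j/\gen{\CC_j}.
\]
Then $(H_j,\CC_j)$ is an $r$-pair, $H_1$ maps onto every $U_j$, and $U$ is the
direct limit of the surjections $U_1\to U_2\to\cdots$.

The next lemma follows the strategy of \cite{JZL}: one first proves that a
relation module is finitely generated, by bounding the dimension of a projective
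module over a division ring.

\begin{lem}\label{lem:LI}
If $U$ is locally indicable, then $U_j\to U$ is an isomorphism for some $j$.
\end{lem}

\begin{proof}
By a theorem of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JZLA}, the rational
group algebra of a locally indicable group embeds in a division ring. Let
$R=\Q U$, and let $D$ be a division ring containing $R$. We write $I(K)$ for the
augmentation ideal of $\Q K$.

For a subgroup $K\leq H$ that maps onto $U$, put $L(K)=R\otimes_{\Q K}I(K)$.
Since $K$ is free, this is a free left $R$-module of rank $\rk K$. If $N_K$
denotes the kernel of $K\to U$, we have the standard exact sequence
\begin{equation}\label{eq:relmod}
0\longrightarrow \Q\otimes N_K^{\mathrm{ab}}\longrightarrow L(K)
\longrightarrow I(U)\longrightarrow 0,
\end{equation}
in which the class of $x\in N_K$ is sent to $1\otimes(x-1)$.

Also put $E(K)=R\otimes_{\Q K}\Q[\CC\cap K]$, where $K$ acts on $\CC\cap K$ by
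conjugation. The stabiliser of $\gamma\in\CC\cap K$ is a cyclic group containing
$\gamma$. Its image in $U$ is finite, and hence trivial because $U$ is
torsion-free. So $E(K)$ is a free $R$-module, with one basis element for each
$K$-conjugacy class in $\CC\cap K$. By \eqref{eq:relmod}, the rule
$1\otimes\gamma\mapsto1\otimes(\gamma-1)$ defines a homomorphism of $R$-modules
$E(K)\to L(K)$.

Let $K$ be $H$ or one of the $H_j$. Adding the last map to the one induced by
the inclusion $H_1\leq K$, we obtain a homomorphism
\[
L(H_1)\oplus E(K)\longrightarrow L(K).
\]
It is surjective, since $K$ is generated by $H_1$ and $\CC\cap K$, and it
splits, since $L(K)$ is free. Denote its kernel by $P(K)$.
Lemma~\ref{lem:count} gives
\[
\dim_D D\otimes_R P(H_j)=\rk H_1+\rk E(H_j)-\rk H_j\leq\rk H_1 .
\]
The modules $L(H)$ and $E(H)$ are the direct limits of the $L(H_j)$ and the
$E(H_j)$. Hence $P=P(H)$ is the direct limit of the $P(H_j)$, and so
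$\dim_D D\otimes_R P\leq\rk H_1$.

The module $P$ is a direct summand of the free module $L(H_1)\oplus E(H)$. Fix a
basis of the latter. The finite-dimensional space $D\otimes_R P$ lies in the
$D$-span of a finite subset $B$ of this basis. Since $R$ embeds in $D$, it
follows that $P$ lies in the $R$-span of $B$. A retraction onto $P$ maps that
span onto $P$, so $P$ is finitely generated.

As $N_H=\gen{\CC}$, the sequence \eqref{eq:relmod} shows that the cokernel of
$E(H)\to L(H)$ is $I(U)$. Therefore the projection of $P$ to $L(H_1)$ is the
kernel of $L(H_1)\to I(U)$, which is $\Q\otimes N_{H_1}^{\mathrm{ab}}$. This
$R$-module is thus generated by the classes of finitely many elements of
$N_{H_1}$. Choose $j$ so that all these elements are trivial in $U_j$, and let
$J$ be the kernel of $U_j\to U$. Then $J$ is the image of $N_{H_1}$, so
$\Q\otimes J^{\mathrm{ab}}=0$. On the other hand, $J$ lies in the kernel of
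$U_j\to G$, and so it is free by Lemma~\ref{lem:free}. Hence $J$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
By Lemma~\ref{lem:free}, $U$ has a locally indicable subgroup of finite index.
That subgroup is itself a finitely generated partial one-relator group, so it is
finitely presented by Lemmas~\ref{lem:LI} and~\ref{lem:count}. Hence $U$ is
finitely presented. The kernel of $H_1\to U$ is therefore the normal closure of
a finite set. If $j$ is so large that this set has trivial image in $U_j$, then
$H'=H_j$ is as required.
\end{proof}


\section{Partial one-relator groups as groups of units}\label{sec:units}

We now relate the groups of the previous section to inverse monoids, and prove
Theorem~\ref{thm:A}.

\begin{pro}\label{pro:subgroups}
Every subgroup of $M=\Inv\pre{A}{u=v}$ is a partial one-relator group.
\end{pro}

\begin{proof}
It suffices to consider a maximal subgroup $G_e$. Let $F=FG(A)$ and
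$r=uv^{-1}\in F$. Let $H\subseteq F$ be the set of elements represented by
labels of paths in $S\Gamma(e)$ from $e$ to a vertex in $G_e$. As the graph is
folded, the end of such a path depends only on the element of $F$ that it
represents. Using the action of $G_e$ on the graph, we see that $H$ is a
subgroup and that taking the end of the path defines a surjective homomorphism
$H\to G_e$. Its kernel $N$ consists of the elements represented by closed paths
at $e$.

Let $y$ label a closed path at $e$. Choose a word $x$ representing $e$. Then
$xx^{-1}y$ and $xx^{-1}$ both represent $e$, so they are joined by a finite
sequence of words in which consecutive terms are either equal in the free
inverse monoid, and so in $F$, or have the forms $\alpha u\beta$ and
$\alpha v\beta$. Every word in the sequence represents $e$, and therefore labels
a closed path at $e$. For a step of the second kind it follows that
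\[
\alpha r\alpha^{-1}=(\alpha u\beta)(\alpha v\beta)^{-1}\in N .
\]
In $F$, the word $y$ is a product of these elements and their inverses.

If $r\neq1$, this shows that $N$ is generated by the set $\CC$ of all conjugates
of $r$ that lie in $N$. Since $N$ is normal in $H$, the pair $(H,\CC)$ is an
$r$-pair, and $G_e\cong H/\gen{\CC}$. If $r=1$ then $N$ is trivial, and we may
take $\CC=\varnothing$ with any non-trivial element in place of $r$.
\end{proof}

For the converse we use conjugation by a new letter to create units, as in
\cite{Gr-Inv,GR}. To see that there are no further units, we let the monoid act
on a graph assembled from blocks in a tree-like way. This method is due to Gray
and Kambites \cite{GK}; see also \cite[Section~5]{DG}.

\begin{pro}\label{pro:realise}
Let $(H,\CC)$ be an $r$-pair in $FG(A)$ with $H$ finitely generated. Then
$H/\gen{\CC}$ is isomorphic to the group of units of a one-relator inverse
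monoid on $|A|+2$ generators.
\end{pro}

\begin{proof}
We may assume that $r$ is cyclically reduced. Let $h_1,\dots,h_k$ be reduced
words forming a basis of $H$, and let $\Gamma$ be a finite connected folded
graph with a base vertex whose closed paths represent the elements of $H$. By
Lemma~\ref{lem:count}, the $H$-conjugacy classes in $\CC$ have finitely many
representatives $\gamma_1,\dots,\gamma_l$. The cyclically reduced closed path
determined by $\gamma_i$ is labelled by a cyclic permutation of $r$. So there is
a word $q_i$, labelling a path from the base vertex to a vertex $s_i$, such that
$r$ labels a closed path at $s_i$ and $\gamma_i=q_irq_i^{-1}$ in $FG(A)$.

Take new letters $z,p$, and put
\[
W=\{z\}\cup\{zh_j^{\pm1}z^{-1}:\ 1\leq j\leq k\}\cup
\{zq_ip^{-1}:\ 1\leq i\leq l\},
\]
\begin{equation}\label{eq:M}
M=\Inv\Big\langle A,z,p\ \Big|\
\Big(\prod_{x\in W}xx^{-1}\Big)\,prp^{-1}=1\Big\rangle .
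\end{equation}
The only idempotent right unit is $1$. Hence the defining relation is equivalent
to the relations $xx^{-1}=1$ ($x\in W$) together with $prp^{-1}=1$.

In particular, the words $zh_jz^{-1}$ represent units, so
$h_j\mapsto zh_jz^{-1}$ extends to a homomorphism $\theta:H\to U(M)$. By (I1),
$\theta(h)$ is represented by $zhz^{-1}$ for every reduced word $h\in H$. The
word
\[
(zq_ip^{-1})(prp^{-1})(zq_ip^{-1})^{-1}
\]
represents $1$ and freely reduces to $z\gamma_iz^{-1}$. So $\theta(\gamma_i)=1$,
again by (I1), and $\gen{\CC}\leq\ker\theta$. We must show that equality holds
and that $\theta$ is onto.

Let $\Delta$ be the regular covering of $\Gamma$ corresponding to the normal
subgroup $\gen{\CC}$ of $H$, with a base vertex over that of $\Gamma$. We define
two kinds of blocks.
\begin{itemize}
\item A \emph{$z$-block} is a copy of $\Delta$, together with an edge labelled
$z$ into each vertex over the base vertex of $\Gamma$, and an edge labelled $p$
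into each vertex over $\{s_1,\dots,s_l\}$. The added edges start at distinct new
vertices. The \emph{entrance} is the initial vertex of the $z$-edge into the
base vertex of $\Delta$.
\item A \emph{$p$-block} is a cycle labelled $r$, together with an edge labelled
$p$ from a new vertex, the \emph{entrance}, into the initial vertex of the
cycle.
\end{itemize}
Start with a single vertex $o$. At every vertex with no outgoing $z$-edge attach
a new $z$-block by its entrance, and at every vertex with no outgoing $p$-edge
attach a new $p$-block by its entrance. Repeat this indefinitely, and call the
resulting graph $\Omega$. An attachment gives an existing vertex only one
further edge, an outgoing $z$-edge or $p$-edge that it lacked. Thus $\Omega$ is
folded.

Every $z$-edge ends over the base vertex of $\Gamma$ in some copy of $\Delta$,
so every word of $W$ can be read from every vertex of $\Omega$. Since
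$\CC\subseteq\gen{\CC}$, the word $r$ labels a closed path at the end of every
$p$-edge. By (I3), $M$ acts on the vertices of $\Omega$. For $h\in H$, the path
from $o$ labelled $zhz^{-1}$ is closed only if $h\in\gen{\CC}$. Therefore
$\ker\theta=\gen{\CC}$.

By (I1), each prefix of the relator is equal in $M$ to a prefix of a word in
$W\cup\{prp^{-1}\}$. Let $y$ be a non-empty prefix of such a word, and suppose
that it represents a unit. Then $y^{-1}$ can be read from $o$. The only edges at
$o$ are its outgoing edges labelled $z$ and $p$, so $y$ ends in $z^{-1}$ or
$p^{-1}$. Thus $y$ is one of $zh_j^{\pm1}z^{-1}$, $prp^{-1}$ or $zq_ip^{-1}$.
The last case is impossible: a path from $o$ labelled $pq_i^{-1}$ ends on the
cycle of a $p$-block, where there is no incoming $z$-edge. In the other cases
$y$ represents an element of $\theta(H)$. By (I2), $\theta$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
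The implication (1)$\Rightarrow$(2) follows from (I2), (2)$\Rightarrow$(3) from
Proposition~\ref{pro:subgroups}, (3)$\Rightarrow$(4) from Theorem~\ref{thm:fp},
and (4)$\Rightarrow$(1) from Proposition~\ref{pro:realise}. Condition (3) passes
to finitely generated subgroups, so the last assertion also follows from
Theorem~\ref{thm:fp}.
\end{proof}


\section{Lifting embeddings in one-relator groups}\label{sec:lift}

In this section $H$ is a free group of finite rank $k\geq3$, and
$w_1,\dots,w_l$ ($l\geq1$) are non-simple elements of $H$ that generate pairwise
non-conjugate maximal cyclic subgroups. For $n\geq2$ put
\[
Q_n=H/\ncl{w_1^n,\dots,w_l^n},
\]
and let $\pi:H\to Q_n$ be the quotient map. We also fix the constant
\[
\kappa=4k+1 .
\]

\begin{thm}\label{thm:lift}
There is a number $n_0$, depending only on $H$ and $w_1,\dots,w_l$, such that
the following holds for all $n\geq n_0$. Let $G=\Gp\pre{X}{\rho^m=1}$, where
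$m\geq1$ and $\rho$ is a non-empty cyclically reduced word that is not a proper
power, and let $\psi:Q_n\to G$ be an embedding. Then $\psi\circ\pi$ lifts to an
injective homomorphism $\varphi:H\to FG(X)$ such that each $\varphi(w_i)$ is
conjugate to a power of $\rho$.
\end{thm}

It is essential that $n_0$ does not depend on $X$ or $\rho$. This uniformity
comes from two lemmas on periodic paths, whose constants depend only on the
rank.

\subsection{Periodic paths in graphs of bounded rank}

Let $\lambda$ be a cyclically reduced closed path of length $\ell\geq1$ in a
finite graph $\Sigma$, and suppose that $\lambda$ is not a proper power. Let
$\Gamma\to\Sigma$ be a morphism of graphs, not necessarily an immersion. We say
that a path $P$ in $\Gamma$ \emph{follows} $\lambda$ if its image in $\Sigma$ is
a subpath of a positive power of $\lambda$. Such a path is \emph{unwound} if it
has no closed subpath whose length is a positive multiple of $\ell$.

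View $\lambda$ as an immersion of a circle $S$ in $\Sigma$. Louder and Wilton
\cite{LW} proved that $\lambda$ has a \emph{stacking}: a continuous function
$h:S\to\mathbb{R}$ such that $(\lambda,h):S\to\Sigma\times\mathbb{R}$ is
injective. The next lemma is a quantitative version, for paths, of their
counting argument for closed loops.

\begin{lem}\label{lem:stack}
Let $\Gamma$ be finite and connected, of rank at most $k$, and let $P$ be an
unwound path of length $N\geq\kappa\ell$ following $\lambda$. Then $P$ has a
subpath of length at least $N/\kappa$, each of whose edges and interior vertices
is visited by $P$ exactly once.
\end{lem}

\begin{proof}
View $P$ as an immersion of a subdivided interval $I$ in $\Gamma$. Its image in
$\Sigma$ factors through an immersion $I\to S$, and we give each point of $I$
the height of its image in $S$. Two points of $I$ with the same image in
$\Gamma$ and the same height have the same image in $S$. Since $P$ is unwound,
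they are equal. Consequently the vertices of $I$ over a given vertex of $\Gamma$
are totally ordered by height, and so are the open edges of $I$ over a given
edge.

Call a vertex or an open edge of $I$ \emph{top} if it is the highest one over
its image, and let $I^+$ be the union of the top vertices and edges. If an edge
$f'$ lies above an edge $f$, then each end of $f'$ lies above the corresponding
end of $f$; the two ends are distinct because $P$ is an immersion. So the edges
at a top vertex are top, that is, $I^+$ is open in $I$.

The top vertices and edges correspond bijectively to the vertices and edges of
the connected graph $P(I)$, which has rank at most $k$. Hence the number of top
edges exceeds the number of top vertices by at most $k-1$. Suppose that
$I^+\neq I$. A component of $I^+$ then contributes $0$ to this difference if it
contains an end of $I$, and $1$ otherwise. It follows that $I^+$ has at most
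$2(k-1)+2=2k$ frontier points in $I$, and this is also true if $I^+=I$. The same
bound holds for the set $I^-$ of \emph{bottom} vertices and edges, defined
dually.

Cut $I$ at the frontier points of $I^+$ and $I^-$. There are at most $\kappa$
pieces, so one of them, $J$, has length at least $N/\kappa\geq\ell$. In
particular $J$ maps onto $S$. Some edge of $S$ is the highest one over its image
in $\Sigma$, and every edge of $I$ that maps to it is top. So the interior of
$J$ meets $I^+$. Having no frontier points of $I^+$, it is contained in $I^+$.
In the same way it is contained in $I^-$. A vertex or an edge that is both top
and bottom is the only one over its image, so $J$ gives the required subpath.
\end{proof}

\begin{lem}\label{lem:block}
Let $\Gamma$ be a core graph with $\pi_1\Gamma=H$, and let $T$ be its universal
cover. Let $V$ be a non-trivial proper free factor of $H$, with minimal
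invariant subtree $T_V$, and let $u\in H$ be non-simple. Then every segment
contained in both $T_V$ and the axis of $u$ has length less than $3\kappa\|u\|$.
\end{lem}

\begin{proof}
Replacing $u$ by its root, we may assume that it is not a proper power. Let
$\lambda$ be the cyclically reduced closed path in $\Gamma$ determined by $u$,
of length $\ell=\|u\|$. If the lemma fails, then the core graph
$\Theta=V\backslash T_V$, which is immersed in $\Gamma$, contains a path $P$ of
length $3\kappa\ell$ following $\lambda$.

Attach subdivided loops at a vertex of $\Theta$, spelling a basis of a free
complement of $\pi_1\Theta$ in $\pi_1\Gamma$. This gives a graph
$\Gamma_0\supseteq\Theta$ and a morphism $\Gamma_0\to\Gamma$ that induces an
isomorphism of fundamental groups. By \cite{Sta}, it factors as
\[
\Gamma_0\to\Gamma_1\to\dots\to\Gamma_q=\Gamma,
\]
where each map identifies a single pair of edges and is a homotopy equivalence.
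Let $P_i$ be the image of $P$ in $\Gamma_i$. The path $P_0$ is unwound, since no
non-trivial power of $u$ is conjugate into $V$, while $P_q$ is not. Choose $i$
such that $P_i$ is unwound and $P_{i+1}$ is not.

By Lemma~\ref{lem:stack}, at least three edges of $\Gamma_i$ are crossed exactly
once by $P_i$. One of them is not involved in the next fold, so its image $f$ in
$\Gamma_{i+1}$ is crossed exactly once by $P_{i+1}$. The edge $f$ lies on a
cyclically reduced closed path, because every edge of $\Theta$ does and
$\Theta\to\Gamma_{i+1}$ is an immersion. Now $P_{i+1}$ has a closed subpath of
length $d\ell$ for some $d\geq1$. This subpath represents a conjugate of $u^d$
and crosses $f$ at most once. By (F1), $u^d$ is simple, which is a
contradiction.
\end{proof}

\subsection{Torsion in the groups $Q_n$}

Fix a basis $x_1,\dots,x_k$ of $H$. We may assume that the $w_i$ are cyclically
reduced in this basis. Let $s$ be the maximum of their lengths $|w_i|$.

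\begin{lem}\label{lem:sc}
If $n\geq\max\{12s,6\kappa\}$, then $Q_n$ is hyperbolic and the following hold.
\begin{enumerate}
\item If $1\neq g\in H$ and $\pi(g)$ has finite order, then in the Cayley tree
of $H$ the axis of some conjugate of $g$ shares a segment of length greater than
$n|w_i|/2$ with the axis of some $w_i$. Moreover, $g$ is not simple.
\item Each $\pi(w_i)$ has order $n$.
\item The group $Q_n$ cannot be generated by fewer than $k$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
By (F2), two distinct translates of axes of the $w_i$ overlap in length less
than $2s$. So the pieces of the presentation of $Q_n$ have length less than
$2s\leq n/6$, and the presentation satisfies $C'(1/6)$. Thus $Q_n$ is
hyperbolic, and by Greendlinger's Lemma \cite[Section~V.4]{LSch} every non-empty
reduced word that is trivial in $Q_n$ contains more than half of a cyclic
permutation of some $w_i^{\pm n}$.

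Applying this to a cyclically reduced conjugate of a power of $g$ gives the
first assertion of (1). If $g$ were simple, then the axis in question would lie
in $T_V$ for a proper free factor $V$. As $n/2\geq3\kappa$, this contradicts
Lemma~\ref{lem:block} for the rose on $x_1,\dots,x_k$.

Let $d$ be the order of $\pi(w_j)$, a divisor of $n$. The word $w_j^d$ contains
more than half of a relator. This subword is longer than $2s$, so the relator
comes from $w_j$ itself. Hence $d>n/2$, which proves (2). Finally, (3) holds
because $Q_n$ maps onto $(\Z/n\Z)^k$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:lift}}

Put
\[
n_0=9s(k-1)\kappa+1,
\]
and let $n\geq n_0$, so that Lemma~\ref{lem:sc} applies. Let $\psi:Q_n\to G$ be
an embedding, and let $\ell$ be the length of $\rho$. By Lemma~\ref{lem:sc}(2)
and Theorem~\ref{thm:classical}(1) we have $m\geq n$, so
\begin{equation}\label{eq:m}
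m-1\geq9s(k-1)\kappa .
\end{equation}

A \emph{model} is a finite connected graph $\Gamma$ labelled by $X$, together
with an isomorphism $H\to\pi_1\Gamma$, such that the homomorphism $H\to G$ given
by reading labels is equal to $\psi\circ\pi$ up to conjugation in $G$. The
choice of a base vertex is immaterial. Models exist, since a subdivided rose can
be labelled suitably. Fix a model $\Gamma$ with the least possible number of
edges. We regard $\rho$ as a closed path in the rose on $X$.

\smallskip
\emph{Step 1: $\Gamma$ is a folded core graph.}
A vertex of degree one could be removed. If $\Gamma$ is not folded, perform a
fold. If this is a homotopy equivalence, we obtain a smaller model. Otherwise we
obtain a graph of rank $k-1$ whose fundamental group maps onto a conjugate of
$\psi(Q_n)$, contrary to Lemma~\ref{lem:sc}(3).

It follows that reading labels gives an injective homomorphism
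$\varphi:H\to FG(X)$. After a conjugation, $\varphi$ is a lift of
$\psi\circ\pi$.

\smallskip
\emph{Step 2: no path in $\Gamma$ of length $(m-1)\ell$ following $\rho$ is
unwound.}
We use a surgery of the kind introduced by Arzhantseva and Ol'shanskii
\cite{AO}. Suppose that $P$ is such a path, with label $\rho_*^{m-1}$ for a
cyclic permutation $\rho_*$ of $\rho$. The graph $\Gamma$ has at most $2k-2$
vertices of degree greater than two, and the interior of the subpath given by
Lemma~\ref{lem:stack} passes through each of them at most once. So this subpath
contains an arc $\alpha$ whose interior vertices have degree two, and whose
length is at least
\[
\frac{(m-1)\ell}{(2k-1)\kappa}>\ell ,
\]
by \eqref{eq:m}. Attach to $\Gamma$ a new arc $\beta$ labelled $\rho_*$, from
the end of $P$ to its start, and then attach a disc along $P\beta$. The label of
$P\beta$ is trivial in $G$, so reading labels defines a homomorphism from the
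fundamental group of this complex to $G$. The boundary of the disc crosses each
of $\alpha$ and $\beta$ exactly once. Hence the complex collapses through
$\beta$ onto $\Gamma$, and through $\alpha$ onto the graph obtained from
$\Gamma\cup\beta$ by deleting the interior of $\alpha$. The latter graph is
therefore a model. It has fewer edges than $\Gamma$, a contradiction.

\smallskip
From now on, axes and translation lengths refer to the action of $H$ on the
universal cover $T$ of $\Gamma$. Fix $i$ and write $w=w_i$.

\smallskip
\emph{Step 3: there is a non-simple $u\in H$, with $\varphi(u)$ conjugate to a
power of $\rho$, whose axis shares with the axis of $w$ a segment $\sigma$ of
length $|\sigma|\geq9s\kappa\|u\|$.}
The label of the cyclically reduced closed path determined by $w^n$ is a
non-empty reduced word that is trivial in $G$. By
Theorem~\ref{thm:classical}(3), this path or its inverse has a subpath $P$ of
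length $(m-1)\ell$ following $\rho$. By Step~2, $P$ has a closed subpath whose
length is a positive multiple of $\ell$. The label of $P$ has period $\ell$ and
$\Gamma$ is folded, so the whole of $P$ runs around this closed path.

Lifting to $T$, we obtain a segment $\sigma$ of length $(m-1)\ell$ lying on the
axis of $w$ and on the axis of an element $u$ with $\varphi(u)$ conjugate to
$\rho^d$, for some $d\geq1$. We may take $u$ not to be a proper power in $H$.
The element $\psi(\pi(u))$ has finite order, and $\psi$ is injective. So $u$ is
not simple, by Lemma~\ref{lem:sc}(1). Theorem~\ref{thm:cycles}(2), applied to
$\varphi(H)$, now gives $d\leq k-1$. Hence $\|u\|=d\ell\leq(k-1)\ell$, and the
claim follows from \eqref{eq:m}.

\smallskip
\emph{Step 4: $u$ and $w$ commute.}
Suppose not. Then $|\sigma|<\|u\|+\|w\|$ by (F2), and since
$|\sigma|\geq2\|u\|$ we get $|\sigma|<2\|w\|$. Choose a vertex $o$ on the axis
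of $x_1$. The geodesic $[o,w^3o]$ contains a segment of the axis of $w$ of
length $3\|w\|$. So, after translating $\sigma$ and conjugating $u$ by a power
of $w$, we may assume that $\sigma\subseteq[o,w^3o]$.

The word $w^3$ has length at most $3s$ in $x_1,\dots,x_k$. Therefore $[o,w^3o]$
is covered by at most $3s$ translates of the geodesics $[o,x_jo]$. One of these
translates, say $g[o,x_jo]$, shares with $\sigma$ a segment of length at least
$|\sigma|/(3s)\geq3\kappa\|u\|$. The subgroup $V=\gen{x_1,x_j}$ is a proper free
factor of $H$, because $k\geq3$. Its minimal subtree contains $o$, and hence
contains $[o,x_jo]$. This contradicts Lemma~\ref{lem:block} for the free factor
$gVg^{-1}$.

\smallskip
Thus $\varphi(w)$ commutes with a conjugate of $\rho^d$. Since $\rho$ is not a
proper power, $\varphi(w)$ is conjugate to a power of $\rho$. This completes the
proof of Theorem~\ref{thm:lift}. \qed


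\section{The question of embeddability}\label{sec:example}

The last ingredient is Ivanov's theorem on the existence of \emph{C-test words}.

\begin{thm}[Ivanov \cite{Iva}]\label{thm:test}
Every free group $H$ of finite rank at least two contains an element $w\neq1$
with the following property. If $\alpha,\beta$ are homomorphisms from $H$ to a
free group and $\alpha(w)=\beta(w)\neq1$, then $\alpha$ and $\beta$ differ by an
inner automorphism of the target.
\end{thm}

The same conclusion clearly holds if $\alpha(w)$ and $\beta(w)$ are non-trivial
and merely conjugate. The property passes from $w$ to its roots and to its
images under automorphisms of $H$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $F=FG(a,t)$, and let $H$ be the kernel of the homomorphism $F\to\Z/5\Z$ with
$a\mapsto0$ and $t\mapsto1$. It is free of rank $6$, with basis
\begin{equation}\label{eq:basis}
a,\quad tat^{-1},\quad t^2at^{-2},\quad t^3at^{-3},\quad t^4at^{-4},\quad t^5 .
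\end{equation}
Let $\tau$ be the automorphism $h\mapsto tht^{-1}$ of $H$. Then $\tau^5$ is
inner, and the action on the abelianisation of $H$ shows that $\tau^i$ is not
inner unless $5$ divides $i$. Choose $w\in H$ as in Theorem~\ref{thm:test}. We
may assume that $w$ is not a proper power in $H$, and that it is a cyclically
reduced word in $a,t$. Put $w_i=\tau^i(w)$ for $0\leq i\leq4$.

Every automorphism of $H$ that fixes the conjugacy class of $w$ is inner. This
has two consequences. First, $w$ is not simple: otherwise it would omit a letter
of some basis, and inverting that letter would be a non-inner automorphism
fixing $w$. So none of the $w_i$ is simple. Second, the maximal cyclic subgroups
$\gen{w_0},\dots,\gen{w_4}$ are pairwise non-conjugate in $H$. Indeed, if $w_i$
is conjugate to $w_j^{\pm1}$, then $\tau^{2(i-j)}$ fixes the conjugacy class of
$w$, whence $i=j$.

We impose relations on only four of these five elements, and set
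\[
U=H/\ncl{w_0^n,\,w_1^n,\,w_2^n,\,w_3^n},
\]
with the normal closure taken in $H$. Choose $n$ so large that
Theorem~\ref{thm:lift} and Lemma~\ref{lem:sc} apply to $w_0,\dots,w_3$. By (F2),
the overlaps between the axis of $w_4$ and translates of the axes of
$w_0,\dots,w_3$ are bounded independently of $n$. So, by Lemma~\ref{lem:sc}(1),
we may also choose $n$ so that
\begin{equation}\label{eq:infinite}
\text{the image of $w_4$ in $U$ has infinite order.}
\end{equation}

The group $U$ is hyperbolic by Lemma~\ref{lem:sc}. Its four relators are all
conjugate to $w^n$ in $F$. Hence, by Proposition~\ref{pro:realise}, $U$ is
isomorphic to the group of units of a one-relator inverse monoid.

Suppose that $U$ embeds in a one-relator group $G$. Since $U$ is finitely
generated and has torsion, we may assume that $G=\Gp\pre{X}{\rho^m=1}$ with $X$
finite and $\rho$ as in Theorem~\ref{thm:lift}. That theorem gives an injective
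homomorphism $\varphi:H\to FG(X)$ inducing the embedding, such that
$\varphi(w_i)$ is conjugate to $\rho^{d_i}$, with $d_i\neq0$, for
$0\leq i\leq3$. By Theorem~\ref{thm:cycles}(2),
\[
|d_0|+|d_1|+|d_2|+|d_3|\leq\rk H-1=5 .
\]
So at least three of the $d_i$ lie in $\{1,-1\}$, and $d_i=d_j$ for some
$i\neq j$.

Write $\alpha\sim\beta$ when two homomorphisms $H\to FG(X)$ differ by an inner
automorphism of $FG(X)$. This equivalence relation is preserved by precomposing
with automorphisms of $H$. The elements $\varphi(\tau^i(w))$ and
$\varphi(\tau^j(w))$ are conjugate and non-trivial, so
$\varphi\circ\tau^i\sim\varphi\circ\tau^j$ by the choice of $w$. Thus the
subgroup
\[
\{c\in\Z:\ \varphi\circ\tau^c\sim\varphi\}
\]
of $\Z$ contains $i-j$. It also contains $5$, and therefore it is all of $\Z$.
In particular, $\varphi(w_4)$ is conjugate to $\varphi(w_0)$, and so it has
finite order in $G$. As $U$ embeds in $G$, this contradicts
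\eqref{eq:infinite}.
\end{proof}

\begin{rmk}
The monoid in Theorem~\ref{thm:B} has the four generators $a,t,z,p$. It is given
by \eqref{eq:M} with $r=w^n$, with the words \eqref{eq:basis} as the $h_j$, and
with $1,t,t^2,t^3$ as the $q_i$. By Lemma~\ref{lem:free}, its group of units is
an extension of a free group by a subgroup of index five in
$\Gp\pre{a,t}{w^n=1}$.
\end{rmk}

Our obstruction uses torsion to locate the relator of the target group. This
leaves the following question.

\begin{prb}
Is there a one-relator inverse monoid whose group of units is torsion-free and
embeds in no one-relator group?
\end{prb}


\end{document}
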